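\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vphi}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\newcommand{\ns}[1]{\|#1\|_{(s)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Removable singularities for parabolic equations]{Removable singularities for bounded solutions of parabolic equations of arbitrary order}
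\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the removable sets for bounded solutions of $\partial_tf+(-\Delta)^sf=0$, for every $s>0$, and of all strongly parabolic systems with constant coefficients of the same homogeneity. For $s>1/2$, and in particular for the heat equation, removability is a bilipschitz invariant, and a set of finite critical measure is removable if and only if it is purely unrectifiable. We also disprove a conjecture of Mateu and Prat.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Painlev\'e problem for parabolic equations, which asks for a metric description of the compact sets that are removable for bounded solutions. It originates in the work of Mateu and Prat \cite{MP} on the fractional heat operator $\Theta^s=\partial_t+(-\Delta)^s$. Points of $\R^{N+1}=\R^N\times\R$ are written $\bx=(x,t)$ and $\by=(y,u)$.

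Fix any $s>0$ and put $m=2s$. We consider the operators
$$L=\partial_t+a(D),$$
acting on $\C^d$-valued functions, where $a(D)$ is a Fourier multiplier in $x$. The $d\times d$ matrix $a(\xi)$ is smooth for $\xi\ne0$, positively homogeneous of degree $m$, and for some $c>0$ it satisfies
\begin{equation}\label{coerc}
\re\,(a(\xi)z,z)\ge c\,|\xi|^m|z|^2,\qquad z\in\C^d.
\end{equation}
Examples are $\Theta^s$, the heat operator, $\partial_t+\Delta^2$, $\partial_t-(1+i)\Delta$ and the parabolic Lam\'e system. The fundamental solution $P(x,t)$ of $L$ vanishes for $t\le0$ and has spatial Fourier transform $e^{-ta(\xi)}$ for $t>0$. When $L=\Theta^s$ we call it $P_s$.

The geometry of $L$ is given by
$$|\bx-\by|_p=\max\big(|x-y|,|t-u|^{1/m}\big),$$
which is a distance if $s\ge1/2$ and a power of a distance otherwise. Its closed balls, Hausdorff measures and Hausdorff dimension are denoted by $B_p(\bx,r)$, $\HH_p^\alpha$ and $\dim_{H,p}$. A positive measure $\mu$ has $N$-growth with constant $A$ if $\mu(B_p(\bx,r))\le Ar^N$ for all balls.

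A compact set $E$ is \emph{removable for $L$} if, for every open set $\Omega$, each $f\in L^\infty(\R^{N+1})$ with $Lf=0$ in $\Omega\setminus E$ satisfies $Lf=0$ in $\Omega$, in the sense of distributions. Following \cite{HP2} and \cite{MP}, set
$$\gamma_L(E)=\sup\{|\langle\nu,1\rangle|:\ \supp\nu\subset E,\ \|P*\nu\|_\infty\le1\},$$
where $\nu$ runs over $\C^d$-valued distributions. We will compare $\gamma_L$ with a capacity that involves no cancellation and depends only on $s$. Let
\begin{equation}\label{defk}
k(\bx)=\frac{|t|}{|\bx|_p^{N+m}},\quad k(0)=0,\qquad
C_s(E)=\sup\{\mu(E):\ k*\mu\le1\text{ in }\R^{N+1}\},
\end{equation}
where $\mu$ runs over the positive measures supported on $E$.

For $L=\Theta^{1/2}$, Mateu and Prat proved that the removable sets are the null sets of $\gamma_L$ and that the critical dimension is $N$. They also gave removable and non-removable examples of that dimension. They asked whether positive measures suffice to compute $\gamma_L$, as they do for analytic capacity \cite{T1}, and observed that the lack of antisymmetry of $P$ obstructs the use of $Tb$ theorems. A symmetric variant of this question was solved in \cite{HMP1}. Recently Mart\'{\i}n-Ag\"uera and Prat \cite{MAP} answered the question itself, for $\Theta^s$ with $0<s\le1$, by means of equilibrium potentials (see also \cite{N}). In particular, for the heat operator $\gamma_L$ is the thermal capacity of \cite{W}, whose null sets are the polar sets. That method rests on the positivity of $P_s$, which is lost for $s>1$, for complex coefficients and for systems. For conditions in terms of Hausdorff measures, see \cite{TW} for the heat equation and \cite{HP1,Kr} for operators of higher order. Such conditions cannot decide the critical case.

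Our main result is that, for all the operators $L$ above and all compact sets,
\begin{equation}\label{main}
\gamma_L(E)\approx C_s(E).
\end{equation}
So all these operators have the same removable sets, and $\gamma_L$ is semiadditive and comparable to its version for positive measures. For $\Theta^s$ with $s<1$ one has $P_s\approx k$ in $\{t>0\}$, and \eqref{main} is essentially the result of \cite{MAP}. For $s\ge1$ no such pointwise estimate holds.

The paper is arranged as follows. Section \ref{s-prelim} collects some auxiliary estimates, and in Section \ref{s-loc} we localize the potentials $P*\nu$. Section \ref{s-pos} contains the geometric core of the paper, a Poincar\'e inequality valid for arbitrary positive measures. It implies that the changes of sign of $P_s$ produce no cancellation in the energy of a positive density. In Section \ref{s-cap} we combine this fact with a Caccioppoli estimate to prove \eqref{main}. Neither a maximum principle nor a $Tb$ theorem is used. An elliptic counterpart of \eqref{main}, for second order equations with complex coefficients, is due to Mazalov \cite{Maz}.

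In Section \ref{s-bilip} we show that, for $s>1/2$, the capacity $\gamma_L(E)$ is determined up to constants by the metric space $(E,|\cdot|_p)$. Consequently
$$\gamma_L(\Psi(E))\approx\gamma_L(E)\quad\text{for every bilipschitz map }\Psi:E\to\R^{N+1}.$$
This is a parabolic analogue of a theorem of Tolsa \cite{T2}, and here $\Psi$ need only be defined on $E$. In Section \ref{s-rect} we determine, for every $s>0$, the removable sets of $\sigma$-finite measure $\HH^N_p$. For $s>1/2$ they are exactly the purely $N$-unrectifiable ones, in analogy with David's solution of Vitushkin's conjecture \cite{D}. To our knowledge these two results are new even for the polar sets of the heat equation. Both fail for $s\le1/2$, where rectifiability has to be replaced by an integral condition.

Section \ref{s-conj} concerns the capacities $\gamma^s_\Theta$, $s<1/2$, of \cite[Section 8]{MP}. It was conjectured there that they are positive on all sets of parabolic dimension larger than $N+2s-1$. We show that this is false for $1/4<s<1/2$, and that the sharp threshold is $N$.

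As for notation, $A\lesssim B$ stands for $A\le CB$, where $C$ depends only on $L$ unless something else is indicated, and $A\approx B$ for $A\lesssim B\lesssim A$. The mass of $\mu$ is $\|\mu\|$, and $E_\eta$ is the closed Euclidean $\eta$-neighborhood of $E$. Integrals with no measure displayed are taken with respect to $dx\,dt$.

\section{Preliminary estimates}\label{s-prelim}

Fix an integer $M>m$ and a smooth radial function $\psi$ supported in $\{1/2\le|\xi|\le2\}$ with $\sum_{j\in\Z}\psi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\Delta_j=\psi(2^{-j}D)$ and $S_j=\sum_{i\le j}\Delta_i$, acting in $x$. The kernel of $a(D)\Delta_j$ is $A_j(x)=2^{j(N+m)}A_0(2^jx)$, where $A_0$ is a Schwartz function with vanishing moments. Hence
\begin{equation}\label{Aj}
\sum_j|A_j(x)|\lesssim|x|^{-N-m},\qquad \|a(D)g\|_{L^1(\R^N)}\lesssim\|g\|_{W^{M,1}(\R^N)},
\end{equation}
and $\int a(D)g\,dx=0$ for $g\in W^{M,1}(\R^N)$. The same holds for $(-\Delta)^s$ and for the transpose of $a(D)$. In particular, $Lf$ is defined by duality for $f\in L^\infty$.

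\begin{lemma}\label{kernel}
For each multi-index $\alpha$,
$$|\partial_x^\alpha P(x,1)|+|a(D)P(x,1)|\lesssim_\alpha(1+|x|)^{-N-m}.$$
In particular, $|P|\lesssim k$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R^N)$ equal $1$ near $0$, and let $b$ be either $\xi^\alpha(e^{-a}-\chi\,{\rm Id})$ or $ae^{-a}$. By \eqref{coerc}, $\|e^{-ta(\xi)}\|\le e^{-ct|\xi|^m}$. So Duhamel's formula gives $|\partial^\beta b(\xi)|\lesssim_{\beta,l}|\xi|^{m-|\beta|}(1+|\xi|)^{-l}$ for all $\beta$ and $l$. The inverse Fourier transform of $b\,\psi(2^{-j}\cdot)$ is therefore $O(2^{j(N+m)}(1+2^j+2^j|x|)^{-l})$. Summing in $j$ gives the first assertion, and scaling gives the second.
\end{proof}

For a positive measure $\mu$ write $\II(\mu)=\int k*\mu\,d\mu$.

\begin{lemma}\label{basic}
Let $\mu$ be a finite positive measure supported on a compact set $E$.
\begin{itemize}
\item[(a)] If $k*\mu\le1$, then $\mu$ has $N$-growth with constant $\lesssim1$.
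\item[(b)] If $\mu$ has $N$-growth with constant $A$ and $\II(\mu)\le A\|\mu\|$, then $\|\mu\|\lesssim A\,C_s(E)$.
\item[(c)] $C_s(E_\eta)\to C_s(E)$ as $\eta\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
To bound $\mu(B_p(\bx,r))$ in (a), evaluate $k*\mu$ at $(x,t+2r^m)$. Part (c) follows from (a), weak compactness and the lower semicontinuity of $k$.

In (b), the compact set $F=\{\bx\in E:k*\mu(\bx)\le2A\}$ satisfies $\mu(F)\ge\|\mu\|/2$. Given $\bx\notin F$, let $\bx'=(x',t')$ be a nearest point of $F$ and put $r=|\bx-\bx'|_p$. For $\by\in F$ we have $r+|\bx'-\by|_p\lesssim|\bx-\by|_p$ and $|t-u|\le|t'-u|+r^m$. Thus
$$k*(\mu|_F)(\bx)\lesssim k*\mu(\bx')+\int_{|\bx-\by|_p\ge r}\frac{r^m\,d\mu(\by)}{|\bx-\by|_p^{N+m}}\lesssim A.\qedhere$$
\end{proof}

The next lemma is a parabolic form of \cite[Lemma 3.1]{HP1}.

\begin{lemma}\label{partition}
Let $F$ be a compact set covered by the interiors of a family of parabolic balls. Then there are finitely many disjoint balls $B_p(\bx_i,r_i)$ in the family, and smooth functions $\vphi_i\ge0$ supported in $B_p(\bx_i,Cr_i)$, such that $\sum\vphi_i\le1$, $\sum\vphi_i=1$ near $F$, and
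\begin{equation}\label{bump}
|\partial_x^\alpha\partial_t^l\vphi_i|\lesssim_{\alpha,l} r_i^{-|\alpha|-ml}.
\end{equation}
\end{lemma}

\begin{proof}
By Vitali's lemma, choose disjoint balls with $r_1\ge r_2\ge\dots$ such that the balls $B_p(\bx_i,Cr_i/2)$ cover a neighborhood of $F$. Take standard cutoffs $0\le\chi_i\le1$, equal to $1$ on these larger balls and supported in $B_p(\bx_i,Cr_i)$. Put $\vphi_i=\chi_i\prod_{n<i}(1-\chi_n)$. The supports with comparable radii have bounded overlap. Hence $\sum_{n\le i}|\partial_x^\alpha\partial_t^l\chi_n|\lesssim r_i^{-|\alpha|-ml}$ for $(\alpha,l)\ne0$, and \eqref{bump} follows from Leibniz's rule.
\end{proof}

Let $\XX$ be the class of bounded smooth functions $g$ on $\R^{N+1}$ such that each $g(\cdot,t)$ has all its derivatives of order $\ge0$ in $L^2(\R^N)$, and
$$\ns{g}^2:=\iint|(-\Delta)^{s/2}g|^2\approx\sum_j2^{jm}\|\Delta_jg\|_2^2<\infty.$$
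Put $q=m+2$ and $\theta=2/q\in(0,1)$. The following estimates are of a standard type; the proof of (a) is Meyer's \cite{Me}.

\begin{lemma}\label{LP}
Let $g,h\in\XX$.
\begin{itemize}
\item[(a)] If $g$ is real, $\sup_j\|\Delta_jg\|_\infty\lesssim1$, and $\Phi$ is smooth with $\Phi(0)=0$, then
$\ns{\Phi(g)}\lesssim\max_{1\le l\le M+1}\|\Phi^{(l)}\|_\infty\,\ns g$.
\item[(b)] $\ns{gh}\lesssim\|g\|_\infty\ns h+\|h\|_\infty\ns g$.
\item[(c)] $\displaystyle\iiint\frac{|g(x,t)-g(y,t)|^q}{|x-y|^{N+m}}\,dx\,dy\,dt\lesssim\|g\|_\infty^{q-2}\ns g^2$.
\item[(d)] If $\phi\in C_c^\infty$ is real and $|\phi|,|g|,|h|\le1$, then
$$\Big|\iint\big([a(D),\phi]g,h\big)\Big|\lesssim\ns\phi^\theta\big(\ns\phi+\ns g+\ns h\big)^{2-\theta}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Normalize the maximum to be $1$. We have $\Phi(g)=\sum_jb_j\Delta_jg$, where $b_j=\int_0^1\Phi'(S_{j-1}g+\sigma\Delta_jg)\,d\sigma$. Since $\|\nabla_x^lS_jg\|_\infty\lesssim2^{jl}$ for $l\ge1$, we get $\|\nabla_x^lb_j\|_\infty\lesssim2^{jl}$ for $0\le l\le M$. Hence
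$$\|\Delta_i(b_j\Delta_jg)\|_2\lesssim\min(1,2^{(j-i)M})\|\Delta_jg\|_2.$$
As $0<s<M$, Young's inequality for sequences gives (a).

(b) We may assume that $g,h$ are real with supremum norm $1$. Then apply (a) to the two squares in $4gh=(g+h)^2-(g-h)^2$.

(c) We have $\|g(\cdot-y,\cdot)-g\|_q\lesssim\sum_j\min(1,2^j|y|)\|\Delta_jg\|_q$. As $0<m/q<1$, Young's inequality bounds the integral by $C\sum_j2^{jm}\|\Delta_jg\|_q^q$. Finally, $\|\Delta_jg\|_q^q\lesssim\|g\|_\infty^{q-2}\|\Delta_jg\|_2^2$.

(d) Write $a(D)=\sum_ja(D)\Delta_j$, and in the $j$-th term split $\phi=S_{j-5}\phi+\phi_j$. Let $g_j=\sum_{|i-j|\le3}\Delta_ig$, and define $h_j$ likewise. Estimating the two terms of the commutator separately, the functions $\phi_j$ contribute at most
$$C\sum_j2^{jm}\|\phi_j\|_2\big(\|g_j\|_2+\|h_j\|_2\big)\lesssim\ns\phi\big(\ns g+\ns h\big).$$
In the term with $S_{j-5}\phi$ we may replace $g,h$ by $g_j,h_j$. Let $\omega(y)=\|\phi(\cdot-y,\cdot)-\phi\|_q$ and $1/q+1/q^*=1/2$. This term is at most a constant times
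$$\int|A_j|\,\omega\,dy\;\|g_j\|_{q^*}\|h_j\|_2\lesssim\Big(\int|A_j|\,\omega^qdy\Big)^{\frac1q}\big(2^{jm}\|g_j\|_2^2\big)^{\frac1{q^*}}\big(2^{jm}\|h_j\|_2^2\big)^{\frac12}.$$
By H\"older's inequality, \eqref{Aj} and (c), the sum over $j$ is $\lesssim\ns\phi^\theta\ns g^{1-\theta}\ns h$.
\end{proof}

\section{Localization of potentials}\label{s-loc}

We need the following qualitative version of Vitushkin's localization. For $\Theta^{1/2}$, see \cite[Theorem 3.1]{MP}.

\begin{theorem}\label{loc}
If $f\in L^\infty(\R^{N+1})$ and $\vphi\in C_c^\infty(\R^{N+1})$, then $\|P*(\vphi Lf)\|_\infty\lesssim_\vphi\|f\|_\infty$.
\end{theorem}

\begin{proof}
By mollification and weak convergence we may assume that all the derivatives of $f$ are bounded. Since $P*L(\vphi f)=\vphi f$,
$$P*(\vphi Lf)=\vphi f-P*(f\partial_t\vphi)-P*([a(D),\vphi]f).$$
The first two terms are $\lesssim_\vphi\|f\|_\infty$. Let $T_\tau=e^{-\tau a(D)}$ and $\kappa=\min(1,m)/2$. As $\vphi$ has compact support in time, it is enough to prove that
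\begin{equation}\label{comm}
|T_\tau[a(D),b]g(x_0)|\lesssim_\vphi(1+\tau^{-1+\kappa/m})\|g\|_\infty
\end{equation}
for $b=\vphi(\cdot,u)$ and $g=f(\cdot,u)$, uniformly in $u$ and $x_0$.

Let $\tau\le1$, $\tilde b(y)=b(x_0+\tau^{1/m}y)-b(x_0)$ and $\tilde g(y)=g(x_0+\tau^{1/m}y)$. The left side of \eqref{comm} equals
$$\frac1\tau\Big|\int(a(D)P)(-y,1)\,\tilde b(y)\tilde g(y)\,dy-\int P(-y,1)\,\tilde b(y)\,a(D)\tilde g(y)\,dy\Big|.$$
For $|\alpha|\le M$ we have $|\partial^\alpha\tilde b(y)|\lesssim_\vphi\tau^{\kappa/m}(1+|y|)^\kappa$. Transpose $a(D)$ in the second integral. Then Lemma \ref{kernel} and \eqref{Aj} bound both integrals by $C_\vphi\tau^{\kappa/m}\|g\|_\infty$. For $\tau>1$ the same computation applies without dilation, because $\|P(\cdot,\tau)\|_{W^{M,1}}\lesssim1$.
\end{proof}

\begin{coro}\label{remov}
A compact set $E$ is removable for $L$ if and only if $\gamma_L(E)=0$.
\end{coro}

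\begin{proof}
If $\nu\neq0$ is supported on $E$ and $f=P*\nu$ is bounded, then $Lf=\nu$, as one sees by mollifying. So $E$ is not removable. Conversely, suppose that $\gamma_L(E)=0$, that $f$ is bounded and that $Lf=0$ in $\Omega\setminus E$. For $\vphi\in C_c^\infty(\Omega)$, the distribution $\vphi Lf$ is supported on $E$ and has bounded potential. Hence $\langle Lf,\vphi\rangle=0$.
\end{proof}

\section{The energy of positive measures}\label{s-pos}

Let $G(x,t)=P_s(x,|t|)$. For real $\mu\in C_c^\infty(\R^{N+1})$ set
$$\EE(\mu)=\iint(G*\mu)\,\mu=c\int\widehat G\,|\widehat\mu|^2d\xi\,d\tau,\qquad\widehat G(\xi,\tau)=\frac{2|\xi|^m}{|\xi|^{2m}+\tau^2}.$$
This section is devoted to the following theorem.

\begin{theorem}\label{energy}
For every $s>0$ and every nonnegative $\mu\in C_c^\infty(\R^{N+1})$, we have $\II(\mu)\approx\EE(\mu)$.
\end{theorem}

We first express $\II$ on the Fourier side. If $W$ is the Gaussian heat kernel, then
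$$k(x,t)\approx\int_0^\infty W(x,r^2)\,\frac{|t|}{r^m}\,e^{-|t|/r^m}\,\frac{dr}r.$$
Transforming in $x$, integrating by parts in $r$ and then transforming in $t$, we find that the Fourier transform of the right side is $\frac4m w$, where
$$w(\xi,\tau)=\int_0^\infty r^2|\xi|^2e^{-r^2|\xi|^2}\frac{r^m}{1+r^{2m}\tau^2}\,\frac{dr}r.$$
Put $r_j=2^{j/m}$. The fraction $r^m/(1+r^{2m}\tau^2)$ changes at most by a factor $\lambda^m$ when $r$ is multiplied by $\lambda\ge1$. So the range $r\le1/|\xi|$ dominates the integral, and
\begin{equation}\label{wsum}
w(\xi,\tau)\approx\sum_{j\in\Z}\min\big(|r_j\xi|^2,|r_j\xi|^{-m-1}\big)\frac{2^j}{1+4^j\tau^2}\lesssim|\xi|^{-m}.
\end{equation}
For the same reason, if $b=|\xi|\,|\tau|^{-1/m}\le1$, then
\begin{equation}\label{wsmall}
w(\xi,\tau)\approx\frac{b^2}{|\tau|}\Big(1+\int_1^{1/b}r^{1-m}dr\Big).
\end{equation}
Write $\JJ(\mu)=\int w|\widehat\mu|^2d\xi\,d\tau$. Then $\II(\mu)\approx\JJ(\mu)<\infty$ for $0\le\mu\in C_c^\infty$. By mollification and Fatou's lemma, every positive measure with compact support satisfies
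\begin{equation}\label{Jbound}
\II(\mu)+\JJ(\mu)\lesssim\|\mu\|\sup k*\mu.
\end{equation}

If $m<2$, then $w\lesssim\widehat G$ and the theorem is immediate. If $m\ge2$, the quotient $w/\widehat G$ is unbounded, and the positivity of $\mu$ must be used. It enters through the following Poincar\'e inequality. The essential point is that the constants grow almost linearly in $\lambda$.

\begin{lemma}\label{poincare}
Let $\mu$ be a finite positive measure with compact support. There are numbers $\beta_j\ge0$ with $\sum_{j\in\Z}\beta_j\lesssim\II(\mu)+\JJ(\mu)$ and the following property. Let $j\in\Z$, $n\ge1$, $\lambda=2^{n/m}$, $r=r_j$ and $R=\lambda r$. Then every continuous pseudodistance $\delta\le1$ on $\supp\mu$ satisfies
\begin{multline}\label{poin}
\frac1{R^N}\iint_{\substack{|x-y|\le R\\|t-u|\le2^{j-1}}}\delta(\bx,\by)\,d\mu(\bx)d\mu(\by)\\
\lesssim\frac\lambda{r^N}\iint_{|t-u|\le2^j}e^{-\frac{|x-y|}{2r}}\,\delta(\bx,\by)\,d\mu(\bx)d\mu(\by)+\lambda\,n\sum_{i=j}^{j+n}\beta_i.
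\end{multline}
The implicit constants depend only on $N$ and $s$.
\end{lemma}

We will join two points by a horizontal chain of about $\lambda$ steps. If the density of $\mu$ is roughly constant along the chain, the triangle inequality applies. Otherwise the density takes an intermediate value somewhere, and this costs energy. A similar principle underlies the Modica--Mortola estimate \cite{MM}.

\begin{proof}
\emph{Step 1: the numbers $\beta_j$.} Let $\rho(x)=c\exp(-\sqrt{1+|x|^2})$, and let $\tilde\rho\ge0$ be smooth and supported in the unit ball, both with integral $1$. Write $\rho_r=r^{-N}\rho(\cdot/r)$, and define $\tilde\rho_r$ likewise. For a half-open interval $I$ of length $2^j$, let $I^\pm$ be its halves, let $\mu_I$ be the projection to $\R^N$ of $\mu|_{\R^N\times I}$, and put
$$f_I=\rho_{r_j}*\mu_I,\qquad\tilde f_I=\tilde\rho_{r_j}*\mu_I,\qquad g_I=(\rho_{r_j}-\rho_{r_{j+1}})*\mu_I.$$
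By the choice of $\rho$,
\begin{equation}\label{harnack}
f_I(x)\le e^{|x-y|/r_j}f_I(y).
\end{equation}
For a function $F$ of intervals let $\Av_jF=2^{-j}\int_\R F([v,v+2^j))\,dv$. Define $\beta_j=\Av_j\beta$, where
$$\beta(I)=\int\rho_{r_j}*\mu_{I^+}\,d\mu_{I^-}+\|f_I-\tilde f_I\|_2^2+\sum_{|\alpha|\le N}\|r_j^{|\alpha|}\partial^\alpha g_I\|_2^2.$$
We have $\Av_j\big(\chi_{I^+}(t)\chi_{I^-}(u)\big)\le2^{-j}|t-u|\,\chi_{\{|t-u|\le2^j\}}$ and
\begin{equation}\label{ksum}
\sum_{j:\,2^j\ge|t|}r_j^{-N}e^{-|x|/(2r_j)}\,2^{-j}|t|\lesssim k(x,t).
\end{equation}
So the first term of $\beta(I)$ contributes at most $C\II(\mu)$ to $\sum\beta_j$. Each of the others has the form $\|\kappa_{r_j}*\mu_I\|_2^2$, for a fixed Schwartz function $\kappa$ with integral zero. By Plancherel's theorem its average is at most
$$C\int|\widehat\kappa(r_j\xi)|^2\frac{2^j}{1+4^j\tau^2}\,|\widehat\mu|^2d\xi\,d\tau.$$
By \eqref{wsum}, these terms contribute at most $C\JJ(\mu)$.

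\smallskip
\emph{Step 2: the set where the density changes.} Let $J$ be an interval of length $2^{j+n}$, and let $\mathcal D_i$ be the family of its dyadic subintervals of length $2^i$. Intervals with no mass will be ignored. Set $K=2e^2$. For $I\in\mathcal D_j$ put
$$V_I=f_I^2\,\chi_{\{f_I/f_J\notin[1/K,K]\}}.$$
We claim that
\begin{equation}\label{V}
\sum_{I\in\mathcal D_j}\int V_I\,dz\lesssim n\sum_{i=j}^{j+n}\sum_{H\in\mathcal D_i}\beta(H).
\end{equation}
Where $f_I>2\tilde f_I$ we have $V_I\le4(f_I-\tilde f_I)^2$. Elsewhere $V_I\le2f_I\tilde f_I\,\chi_{\{V_I\neq0\}}$. If $V_I(z)\ne0$ and $|x-z|\le r$, then $f_I(x)/f_J(x)\notin[1/2,2]$ by \eqref{harnack}, and so $f_I(z)\lesssim(\sqrt{f_I(x)}-\sqrt{f_J(x)})^2$. Writing out $\tilde f_I$ and using Fubini's theorem, we get
$$\int V_I\,dz\lesssim\beta(I)+\int\big(\sqrt{f_I}-\sqrt{f_J}\big)^2d\mu_I.$$
Denote the parent of $H$ by $H^*$ and its sibling by $H'$. Telescoping and the Cauchy--Schwarz inequality give
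$$\sum_{I\in\mathcal D_j}\int\big(\sqrt{f_I}-\sqrt{f_J}\big)^2d\mu_I\le n\sum_{i=j}^{j+n-1}\sum_{H\in\mathcal D_i}\int\big(\sqrt{f_H}-\sqrt{f_{H^*}}\big)^2d\mu_H.$$
For $H\in\mathcal D_i$, comparison of both densities with $\rho_{r_{i+1}}*\mu_H$ shows that
$$\big(\sqrt{f_H}-\sqrt{f_{H^*}}\big)^2\le2\rho_{r_{i+1}}*\mu_{H'}+2g_H^2/f_H.$$
The $\mu_H$-integral of the first term is at most $2\beta(H^*)$. For the second, partition $\R^N$ into cubes $Q$ of side $r_i$. On $Q$ we have $f_H\gtrsim r_i^{-N}\mu_H(Q)$. So Sobolev's inequality on each cube yields
$$\int\frac{g_H^2}{f_H}\,d\mu_H\lesssim\sum_Qr_i^N\sup_Qg_H^2\lesssim\beta(H).$$
This proves \eqref{V}.

\smallskip
\emph{Step 3: chains.} Fix $I\in\mathcal D_j$. For $z,z'\in\R^N$ set
$$U(z,z')=\iint_{t,u\in I}\rho_r(z-x)\rho_r(z'-y)\,\delta(\bx,\by)\,d\mu(\bx)d\mu(\by).$$
The quotient $U(z,z')/(f_I(z)f_I(z'))$ is the mean of $\delta$ with respect to a product of two probability measures, one attached to $z$ and one to $z'$. So it is at most $1$ and satisfies the triangle inequality. Let $|h|\le2R$, $\ell=\lceil2\lambda\rceil$ and $z_i=z+ih/\ell$ for $0\le i\le\ell$. We claim that
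\begin{equation}\label{chain}
U(z_0,z_\ell)\lesssim\sum_{i=0}^{\ell-1}U(z_i,z_{i+1})+\sum_{i=0}^\ell V_I(z_i).
\end{equation}
Let $A=\max_if_I(z_i)$. If $f_I(z_i)\ge A/(eK)^2$ for all $i$, then \eqref{chain} follows from the triangle inequality. Otherwise, since $|z_i-z_{i+1}|\le r$, by \eqref{harnack} there is an index $i$ with
$$\frac A{e^3K^2}\le f_I(z_i)<\frac A{e^2K^2}.$$
Take also $i'$ with $f_I(z_{i'})=A$. As $f_J(z_{i'})\le e^2f_J(z_i)$, the quotient $f_I/f_J$ cannot belong to $[1/K,K]$ at both points. Hence $V_I(z_i)+V_I(z_{i'})\gtrsim A^2\ge U(z_0,z_\ell)$, and \eqref{chain} holds again.

Integrate \eqref{chain} in $z$ and average over $|h|\le2R$. We have
$$\int U(z,z+h)\,dz=\iint_{t,u\in I}(\rho*\rho)_r(h+x-y)\,\delta\,d\mu\,d\mu$$
and $\rho*\rho(x)\lesssim e^{-|x|/2}$. Therefore
$$\frac1{R^N}\iint_{\substack{t,u\in I\\|x-y|\le R}}\delta\,d\mu\,d\mu\lesssim\frac\lambda{r^N}\iint_{t,u\in I}e^{-\frac{|x-y|}{2r}}\,\delta\,d\mu\,d\mu+\lambda\int V_I\,dz.$$
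Now sum over $I\in\mathcal D_j$, use \eqref{V}, and apply $\Av_{j+n}$ in $J$. Since $\Av_{j+n}\sum_{H\in\mathcal D_i}F(H)=\Av_iF$ and $\Av_j(\chi_I(t)\chi_I(u))=(1-2^{-j}|t-u|)_+$, we obtain \eqref{poin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Lemma \ref{kernel} gives $\EE(\mu)\lesssim\II(\mu)$. For the converse we may assume that $m\ge2$. With $\lambda=2^{n/m}$, let
$$\Gamma_n=\iint_{|x-y|\le\lambda|t-u|^{1/m}}\frac{d\mu(\bx)d\mu(\by)}{(\lambda|t-u|^{1/m})^N}.$$
Apply \eqref{poin} with $\delta=\min(1,2^{-j}|t-u|)$, keep on the left only the pairs with $2^{j-2}<|t-u|\le2^{j-1}$, and sum in $j$. By \eqref{ksum}, $\Gamma_n\lesssim\lambda n^2\JJ(\mu)$. Hence
\begin{align*}
\int w(\lambda\xi,\tau)|\widehat\mu|^2d\xi\,d\tau&\approx\iint\lambda^{-N}k\Big(\frac{x-y}\lambda,t-u\Big)\,d\mu\,d\mu\\
&\lesssim\sum_{l\ge0}2^{-l}\,\Gamma_{n+l}\lesssim\lambda n^2\JJ(\mu),
\end{align*}
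where the series converges because $m>1$.

On the set $Z=\{\lambda|\xi|\le|\tau|^{1/m}\}$, \eqref{wsmall} and $m\ge2$ give $w(\xi,\tau)\lesssim n\lambda^{-2}w(\lambda\xi,\tau)$. So the part of $\JJ(\mu)$ coming from $Z$ is at most $Cn^3\lambda^{-1}\JJ(\mu)$. Fix $n$ so that $Cn^3\lambda^{-1}\le1/2$. Outside $Z$ we have $w\lesssim|\xi|^{-m}\lesssim_n\widehat G$. Thus $\JJ(\mu)\le\frac12\JJ(\mu)+C\EE(\mu)$, and the theorem follows.
\end{proof}

\section{The capacities $\gamma_L$ and removable singularities}\label{s-cap}

\begin{theorem}\label{teomain}
For every compact set $E\subset\R^{N+1}$,
$$\gamma_L(E)\approx C_s(E).$$
In particular, $E$ is removable for $L$ if and only if $C_s(E)=0$.
\end{theorem}

The proof requires two lemmas. For $\ve>0$, call $v\in C_c^\infty(\R^{N+1})$ \emph{$\ve$-admissible} if $0\le v\le2$, $\ns v^2\le\ve$ and
\begin{equation}\label{adm}
\Big|\iint g\,\partial_tv\Big|\le\ve^{1/2}\ns g+\ve\|g\|_\infty\qquad\text{for all }g\in\XX.
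\end{equation}
Measuring $\partial_tv$ in a dual norm goes back to Pierre's description of thermal capacity \cite{Pi}. We will also use the classical device of smooth truncation; see for instance \cite{AP}.

\begin{lemma}\label{test}
Let $F\neq\emptyset$ be compact and $\eta>0$. There is an $\ve$-admissible function $v$ with $v\ge1$ on $F$ and $\ve\lesssim C_s(F_\eta)$.
\end{lemma}

\begin{proof}
Choose $r_*>0$ so that $B_p(0,r_*)$ lies in the Euclidean ball of radius $\eta$. Let $\chi\ge0$ be an even smooth function supported in $B_p(0,r_*)$, with integral $1$ and $\chi\lesssim r_*^{-N-m}$. The kernel $G'=G*\chi*\chi$ is even and Lipschitz. Put $r(A)=\max(r_*,\diam_pA)$. Take a finite set $F_0\subset F$ so dense that for each $\bx\in F$ there is $\bx'\in F_0$ with
\begin{equation}\label{net}
|\bx-\bx'|_p<r_*,\qquad r(F)^N\|\nabla G'\|_\infty|\bx-\bx'|\le1/2.
\end{equation}
Consider the positive measures $\omega$ on $F_0$ such that $\omega(A)\le r(A)^N$ for all nonempty $A\subset F_0$. Among them choose one that maximizes
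$$2\|\omega\|-\int G'*\omega\,d\omega.$$
Set $\ve_0=\|\omega\|>0$, $\sigma=\chi*\omega$ and $v_1=G'*\omega=G*\chi*\sigma$.

The measure $\sigma$ has $N$-growth with constant $\lesssim1$. For radii at least $r_*$ this follows from the constraints, and for smaller radii from the pointwise bound $\sigma\lesssim r_*^{-m}$. Comparing $\omega$ with $b\omega$ as $b\to1^-$, we get $\EE(\sigma)\le\ve_0$. So Theorem \ref{energy} and Lemma \ref{basic}(b) give
$$\ve_0\lesssim C_s(F_\eta).$$

The function $v_1$ belongs to $\XX$ and tends to zero at infinity, since $\widehat{v_1}\in L^1$. From $(|\xi|^m+\tau^2|\xi|^{-m})\widehat G^2=2\widehat G$ we obtain
\begin{equation}\label{v1}
\ns{v_1}^2+\|(-\Delta)^{-s/2}\partial_tv_1\|_2^2=2\EE(\chi*\sigma)\le2\ve_0.
\end{equation}
Moreover $|\Delta_jG(\bx)|\lesssim2^{jN}(1+2^j|\bx|_p)^{-N-1}$, and so the growth of $\sigma$ implies $\|\Delta_jv_1\|_\infty\lesssim1$.

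Let $\Phi:\R\to[0,1]$ be smooth, with $\Phi=0$ on $(-\infty,1/6]$ and $\Phi=1$ on $[1/3,\infty)$. Then $\Phi(v_1)\in C_c^\infty$. By Lemma \ref{LP}(a), $\ns{\Phi(v_1)}+\ns{\Phi'(v_1)}\lesssim\ve_0^{1/2}$. By \eqref{v1} and Lemma \ref{LP}(b), for $g\in\XX$,
$$\Big|\iint g\,\partial_t\Phi(v_1)\Big|\lesssim\ve_0^{1/2}\ns{g\,\Phi'(v_1)}\lesssim\ve_0^{1/2}\ns g+\ve_0\|g\|_\infty.$$

It remains to cover the compact set $F'=\{\bx\in F:v_1(\bx)\le1/3\}$. If $\bx\in F'$ and $\bx'$ is as in \eqref{net}, then $v_1(\bx')<1$. Adding a small mass at $\bx'$ would then increase the functional. So $\omega(A)=r(A)^N$ for some $A\subset F_0$ containing $\bx'$. Thus $F'$ is covered by the interiors of balls with $\omega(B_p(\bx',r))\ge r^N$. Apply Lemma \ref{partition} to them and let $v_2=\sum\vphi_i$. The selected balls are disjoint, so \eqref{bump}, \eqref{Aj} and scaling give
$$\|\partial_tv_2\|_1+\|(-\Delta)^sv_2\|_1\lesssim\|\omega\|=\ve_0.$$
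In particular $\ns{v_2}^2=\iint v_2(-\Delta)^sv_2\lesssim\ve_0$. Hence $v=\Phi(v_1)+v_2$ is $C\ve_0$-admissible, and $v\ge1$ on $F$.
\end{proof}

\begin{lemma}\label{cacc}
Let $\nu\in C_c^\infty$ satisfy $\|P*\nu\|_\infty\le1$. If $v$ is $\ve$-admissible and $v\ge1$ on $\supp\nu$, then $|\langle\nu,1\rangle|\lesssim\ve$.
\end{lemma}

\begin{proof}
Let $f=P*\nu$. It vanishes for large negative $t$. Its spatial Fourier transform satisfies
$$|\widehat f(\xi,t)|\le\int_{-\infty}^te^{-c(t-u)|\xi|^m}|\widehat\nu(\xi,u)|\,du,$$
so $f\in\XX$ by Minkowski's inequality.

For $n\ge1$ let $Z_n:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1-2\cdot4^{-n}]$ and to $0$ on $[1-4^{-n},\infty)$, with $|Z_n^{(l)}|\lesssim_l4^{nl}$. Set
$$\zeta_n=Z_n(v),\qquad f_n=\zeta_nf,\qquad Y_n=1+\ve^{-1/2}\ns{f_n}.$$
Then $1-\zeta_n\in C_c^\infty$, $\zeta_n\nu=0$, and $\zeta_{n+1}=1$ on $\supp\zeta_n$. Below, $B>1$ depends only on $L$ and may increase from line to line.

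Let $\phi$ be $1-\zeta_n$ or $1-\zeta_n^2$, and write $\phi=\Phi(v)$. By Lemma \ref{LP}(a), (b) and by \eqref{adm} applied to $g\Phi'(v)$,
\begin{equation}\label{zeta}
\ns\phi\le B^n\ve^{1/2},\qquad\Big|\iint g\,\partial_t\phi\Big|\le B^n\big(\ve^{1/2}\ns g+\ve\|g\|_\infty\big).
\end{equation}
Since $f_n=\zeta_nf=\zeta_nf_{n+1}$, Lemma \ref{LP}(b) also gives
\begin{equation}\label{apriori}
Y_n\le B^n\big(1+\ve^{-1/2}\ns f\big),\qquad Y_n\le B^nY_{n+1}.
\end{equation}
If $\zeta_n(x,t)\ne0$ and $\zeta_{n+1}(y,t)\ne1$, then $|v(x,t)-v(y,t)|\ge4^{-n}/2$. Hence, by \eqref{Aj} and Lemma \ref{LP}(c),
\begin{equation}\label{tail}
\iint\zeta_n\,|a(D)(f-f_{n+1})|\le B^n\ve.
\end{equation}

As $\zeta_nLf=0$, we have
$$\frac d{dt}\int|f_n|^2dx=\int|f_{n+1}|^2\,\partial_t(\zeta_n^2)\,dx-2\re\int(\zeta_na(D)f,f_n)\,dx.$$
The integral of the left side over $(-\infty,T)$ is nonnegative. Insert the identity
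$$\zeta_na(D)f=a(D)f_n+[a(D),1-\zeta_n]f_{n+1}+\zeta_na(D)(f-f_{n+1})$$
and let $T\to\infty$. By \eqref{coerc} and \eqref{tail},
$$\ns{f_n}^2\lesssim\Big|\iint|f_{n+1}|^2\partial_t(\zeta_n^2)\Big|+\Big|\iint\big([a(D),1-\zeta_n]f_{n+1},f_n\big)\Big|+B^n\ve.$$
The first term is at most $B^n\ve Y_{n+1}$, by \eqref{zeta} and Lemma \ref{LP}(b). The second is at most $B^n\ve Y_{n+1}^{2-\theta}$, by Lemma \ref{LP}(d), \eqref{zeta} and \eqref{apriori}. Therefore
$$Y_n\le B^nY_{n+1}^{1-\theta/2}.$$
By \eqref{apriori}, $(1-\theta/2)^n\log Y_n\to0$. So iteration gives
$$\log Y_2\le\log B\sum_{n\ge2}n(1-\theta/2)^{n-2}\lesssim1.$$
That is, $\ns{f_2}\lesssim\ve^{1/2}$.

Finally let $\phi=1-\zeta_1$, which equals $1$ on $\supp\nu$. Since $f-f_2\in C_c^\infty$, we have $\iint a(D)(f-f_2)=0$. Consequently
$$\langle\nu,1\rangle=\iint\phi\,Lf=-\iint f_2\,\partial_t\phi+\iint\phi\,a(D)f_2-\iint\zeta_1\,a(D)(f-f_2).$$
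The middle term is $\lesssim\ns\phi\ns{f_2}\lesssim\ve$. The other two are $\lesssim\ve$ by \eqref{zeta} and \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teomain}]
If $k*\mu\le1$ and $z\in\C^d$ is a unit vector, then $|P*(z\mu)|\lesssim1$ by Lemma \ref{kernel}. So $C_s(E)\lesssim\gamma_L(E)$.

Conversely, let $\nu$ be supported on $E$ with $\|P*\nu\|_\infty\le1$. Mollifying $\nu$, we obtain a smooth function supported on $E_\eta$, with the same integral and with potential bounded by $1$. Lemmas \ref{test} and \ref{cacc} give $|\langle\nu,1\rangle|\lesssim C_s(E_{2\eta})$. Let $\eta\to0$ and use Lemma \ref{basic}(c). The last assertion follows from Corollary \ref{remov}.
\end{proof}

Since $k$ is nonnegative and even in $t$, we obtain the following consequences at once.

\begin{coro}
If $E$ and $E^1,E^2,\dots$ are compact and $E\subset\bigcup_iE^i$, then $\gamma_L(E)\lesssim\sum_i\gamma_L(E^i)$. Moreover, $\gamma_L(E)$ changes at most by a constant factor if $E$ is reflected in time, or if only constant vector multiples of positive measures are allowed in its definition.
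\end{coro}

\section{Bilipschitz invariance for $s>1/2$}\label{s-bilip}

The kernel $k$ singles out the time coordinate. For $s>1/2$ it can be replaced by an intrinsic one. Given $\bx,\by$ in a compact set $E$, let
$$d_E(\bx,\by)=\inf\Big\{\sum_{i=1}^l|\bx_i-\bx_{i-1}|_p^m:\ \bx_0=\bx,\ \bx_l=\by,\ \bx_i\in E\Big\}.$$
This is a continuous pseudodistance on $E$, and $|t-u|\le d_E(\bx,\by)\le|\bx-\by|_p^m$.

\begin{theorem}\label{metric}
Let $s>1/2$ and let $E$ be compact. Then $\gamma_L(E)\approx\sup\mu(E)$, where the supremum is over the positive measures $\mu$ on $E$ such that $\mu(B_p(\bx,r))\le r^N$ for all $\bx\in E$ and $r>0$, and
\begin{equation}\label{intr}
\iint\frac{d_E(\bx,\by)}{|\bx-\by|_p^{N+m}}\,d\mu(\bx)d\mu(\by)\le\mu(E).
\end{equation}
\end{theorem}

\begin{proof}
Such a measure satisfies $\II(\mu)\le\|\mu\|$, so $\|\mu\|\lesssim C_s(E)$ by Lemma \ref{basic}(b). By Theorem \ref{teomain} and Lemma \ref{basic}(a), it remains to show that $k*\mu\le1$ implies \eqref{intr} up to a constant. The integral in \eqref{intr} is comparable to $\sum_jb_j$, where
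$$b_j=r_j^{-N-m}\iint_{|\bx-\by|_p\le r_j}d_E\,d\mu\,d\mu,\qquad r_j=2^{j/m}.$$
The growth of $\mu$ shows that $b=(b_j)$ is a bounded sequence.

Let $n\ge1$, $\lambda=2^{n/m}$, $R=r_{j+n}$ and $\delta=\min(1,d_E/R^m)$. Then
$$b_{j+n}=R^{-N}\iint_{|\bx-\by|_p\le R}\delta\,d\mu\,d\mu.$$
For the pairs in this integral with $|t-u|>2^{j-1}$ we have $R^{-N}\lesssim_nk(\bx-\by)$, and each such pair occurs for at most $n+1$ values of $j$. To the remaining pairs we apply Lemma \ref{poincare}. Splitting into annuli, the first term on the right of \eqref{poin} is at most
$$\lambda^{1-m}\sum_{i\ge0}c_ib_{j+i},\qquad c_0=1,\quad c_i=r_i^{N+m}e^{-r_{i-1}/2}\ \ (i\ge1).$$
Together with \eqref{Jbound}, this gives numbers $b'_j\ge0$ such that
$$b_{j+n}\le C\lambda^{1-m}\sum_{i\ge0}c_ib_{j+i}+b'_{j+n},\qquad\sum_jb_j'\lesssim_n\|\mu\|,$$
with $C$ independent of $n$.

Since $m>1$, we can fix $n$ with $C\lambda^{1-m}\sum c_i\le1/2$. Then $b\le Tb+b'$, where $T$ is a positive operator of norm at most $1/2$ on both $\ell^1(\Z)$ and $\ell^\infty(\Z)$. As $b\in\ell^\infty$, iteration yields $b\le\sum_{l\ge0}T^lb'$. Hence $\sum b_j\le2\sum b'_j\lesssim\|\mu\|$.
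\end{proof}

\begin{coro}\label{bilip}
Let $s>1/2$, let $E$ be compact, and let $\Psi:E\to\R^{N+1}$ be bilipschitz for $|\cdot|_p$. Then $\gamma_L(\Psi(E))\approx\gamma_L(E)$, with constants depending only on $L$ and the bilipschitz constant. In particular this holds for thermal capacity.
\end{coro}

\begin{proof}
Both conditions in Theorem \ref{metric} are preserved, up to constants, when $\mu$ is pushed forward by $\Psi$ or by $\Psi^{-1}$.
\end{proof}

\section{Removable sets with $\sigma$-finite Hausdorff measure $\HH^N_p$}\label{s-rect}

A set $E$ is \emph{purely $N$-unrectifiable} if $\HH^N_p(E\cap\Psi(A))=0$ for every $A\subset\R^N$ and every Lipschitz map $\Psi:A\to(\R^{N+1},|\cdot|_p)$.

\begin{theorem}\label{rect}
Let $s>0$ and let $E$ be a compact set with $\sigma$-finite measure $\HH^N_p$. The following are equivalent:
\begin{itemize}
\item[(a)] $E$ is not removable for $L$.
\item[(b)] $E$ contains the graph of a continuous function $g:A\to\R$, where $A\subset\R^N$ is compact with positive Lebesgue measure and
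\begin{equation}\label{dini}
\int_A\int_A\frac{|g(x)-g(y)|}{|x-y|^{N+2s}}\,dx\,dy<\infty.
\end{equation}
\end{itemize}
If $s>1/2$, they are also equivalent to:
\begin{itemize}
\item[(c)] $E$ is not purely $N$-unrectifiable.
\end{itemize}
\end{theorem}

\begin{proof}
If (b) holds, the lift $\mu$ of Lebesgue measure on $A$ to the graph has $N$-growth and $\II(\mu)<\infty$. So (a) follows from Lemma \ref{basic}(b) and Theorem \ref{teomain}.

Assume (a). We adapt the classical cone argument for rectifiability, whose parabolic version appears in \cite[Section 3]{Mat}. By Theorem \ref{teomain} there is $\mu\ne0$ on $E$ with $k*\mu\le1$. Fix a Borel set $E'\subset E$ with $\mu(E')>0$ and $\HH^N_p(E')<\infty$, and let $\eta>0$.

By Egorov's theorem there is a compact set $F_0\subset E'$, with $\mu(F_0)\ge\mu(E')/2$, on which $\int_{B_p(\bx,r)}k(\bx-\by)\,d\mu(\by)\to0$ uniformly as $r\to0$. We can cover $F_0$ by arbitrarily small balls so that the $N$-th powers of their radii have sum at most $\HH_p^N(E')+1$. One of them, of radius $r$, meets $F_0$ in a compact set $F$ such that
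\begin{equation}\label{F}
\mu(F)\ge c_0r^N,\qquad k*(\mu|_F)\le\eta\ \text{ on }F,
\end{equation}
where $c_0>0$ does not depend on $\eta$. Consider the compact set
$$\Gamma=\{\bx\in F:\ |t-u|\le|x-y|^m\text{ for all }\by\in F\}.$$
For $\bx\in F\setminus\Gamma$, let $h=h(\bx)\in(0,Cr]$ be the supremum of $|t-u|^{1/m}$ over the points $\by\in F$ with $|t-u|>|x-y|^m$. Pick one such point $\bx'=(x',t')$ with $|t-t'|^{1/m}\ge h/2$.

If $\by\in F$ and $|x-y|\le5h$, then $|\bx-\by|_p\le5h$, by the definition of $h$. Also $|t-u|+|t'-u|\ge(h/2)^m$. Hence $k(\bx-\by)+k(\bx'-\by)\gtrsim h^{-N}$, and \eqref{F} gives
$$\mu\big(F\cap(B(x,5h)\times\R)\big)\lesssim\eta\,h^N.$$
The balls $B(x,h(\bx))\subset\R^N$ all lie in a ball of radius $Cr$. So the $5r$-covering lemma yields $\mu(F\setminus\Gamma)\lesssim\eta r^N$. For small $\eta$ we conclude that $\mu(\Gamma)>0$.

The projection $(x,t)\mapsto x$ is an isometry on $\Gamma$. So $\Gamma$ is the graph of a continuous function $g$, and the projection of $\mu|_\Gamma$ has a bounded density, by Lemma \ref{basic}(a). Let $A$ be a compact set of positive measure on which this density is bounded below. Then $\II(\mu)<\infty$ gives \eqref{dini}. This proves (b). It also proves (c), because the graph is isometric to $A$.

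Finally, assume (c) and $s>1/2$. There are a closed set $A\subset\R^N$ and a Lipschitz map $\Psi:A\to E$ with $\HH^N_p(\Psi(A))>0$. By Kirchheim's decomposition and area formula \cite[Lemma 4 and Theorem 7]{Ki}, a Lipschitz map from a closed subset of $\R^N$ into a metric space, whose image has positive $N$-dimensional measure, is bilipschitz on some compact set $A'$ of positive measure. The set $A'\times\{0\}$ satisfies (b), so it is not removable. By Corollary \ref{bilip}, neither is $\Psi(A')\subset E$.
\end{proof}

\begin{rem}
Corollary \ref{bilip} and the implication (c)$\Rightarrow$(a) fail for every $s\le1/2$. Take $g(x)=x_1$ if $s=1/2$, and $g(x)=\sum_{j\ge0}b^{-jm}\cos(b^jx_1)$ with $b$ large if $s<1/2$. The graph of $g$ over a cube is bilipschitz equivalent to a horizontal cube. For each $x$ and $j$, a fixed proportion of the points $y\in B(x,2\pi b^{-j})$ satisfy $|g(x)-g(y)|\gtrsim b^{-jm}$. So the inner integral in \eqref{dini} diverges at every density point of any set $A$, and the graph is removable.
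\end{rem}

\begin{rem}
Condition (b) does not force a horizontal section of $E$ to have positive measure. Let $N=1$, let $A\subset[0,1]$ be a Cantor set of positive length, and let $g(x)=\int_0^x{\rm dist}(y,A)^m\,dy$. Then $|g(x)-g(y)|\le|x-y|^{m+1}$ on $A$. The graph over $A$ is not removable, although it meets each horizontal line at most once.
\end{rem}

\section{The capacities $\gamma^s_\Theta$ for $s\in(1/4,1/2)$}\label{s-conj}

For $1/4<s<1/2$, Mateu and Prat \cite[Section 8]{MP} define $\gamma_\Theta^s(E)$ as the supremum of $|\langle\nu,1\rangle|$ over the distributions $\nu$ supported on $E$ such that
\begin{equation}\label{MPdef}
\|R_j^s(P_s*\nu)\|_\infty\le1\quad(1\le j\le N),\qquad\|K*_tP_s*\nu\|_{*,p}\le1.
\end{equation}
Here $R^s_j$ is the convolution in $x$ with $x_j/|x|^{N+2s}$, the symbol $K*_t$ is the convolution in $t$ with $K(t)=|t|^{\frac1{2s}-2}$, and $\|\cdot\|_{*,p}$ is the parabolic BMO norm. They prove that $\gamma_\Theta^s$ vanishes on sets of zero $\HH_p^{N+2s-1}$ measure, and conjecture that it is positive on sets of larger dimension. We leave aside $s\le1/4$, where the iterated convolution defining their kernel $K$ does not converge.

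\begin{theorem}
Let $1/4<s<1/2$, let $E\subset\R^{N+1}$ be compact, and let $F$ be its projection to $\R^N$.
\begin{itemize}
\item[(a)] If $\HH^{N-2s}(F)=0$, then $\gamma_\Theta^s(E)=0$. In particular, there are compact sets with $\dim_{H,p}E=N>N+2s-1$ and $\gamma_\Theta^s(E)=0$.
\item[(b)] If $\dim_{H,p}E>N$, then $\gamma_\Theta^s(E)>0$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Let $\nu$ be supported on $E$ and satisfy \eqref{MPdef}. We claim that
\begin{equation}\label{gr}
|\langle K*_t\nu,\vphi\rangle|\lesssim r^N
\end{equation}
whenever $\vphi$ is supported in a ball $B=B_p(\bx_0,r)$ and satisfies \eqref{bump} with radius $r$. This is a growth estimate for BMO potentials of the kind proved in \cite{HMP2}, and we include the argument.

By mollification we may assume that $\nu\in C_c^\infty$. Then $P_s*\nu$ and its derivatives are $O((1+|t|)^{-N/m})$, with $N/m>1$. So $f=K*_tP_s*\nu$ is bounded and $\Theta^sf=K*_t\nu$. Let $U_j=\{|x-x_0|\le2^jr,\ |t-t_0|\le r^m\}$ for $j\ge0$, and $U_{-1}=\emptyset$. The function $g=(-\partial_t+(-\Delta)^s)\vphi$ has integral zero and vanishes outside $\bigcup U_j$. It satisfies $|g|\lesssim r^{-m}2^{-j(N+m)}$ on $U_j\setminus U_{j-1}$. If $f_B$ is the mean of $f$ on $B$, the Cauchy--Schwarz and John--Nirenberg inequalities give
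$$\iint_{U_j}|f-f_B|\lesssim(j+1)\,|U_j|^{1/2}|B_p(\bx_0,2^jr)|^{1/2}\approx(j+1)\,2^{j(N+m/2)}r^{N+m}.$$
Since $\langle K*_t\nu,\vphi\rangle=\iint(f-f_B)g$, summing in $j$ proves \eqref{gr}.

The distribution $K*_t\nu$ is supported on $F\times\R$. A cylinder $B(x,r)\times[0,1]$ with $r\le1$ is covered by $Cr^{-m}$ parabolic balls of radius $r$, and so $\HH_p^N(F\times\R)=0$. Given a test function $\vphi$, cover $\supp\vphi\cap(F\times\R)$ by open parabolic balls with $\sum r_i^N$ arbitrarily small. Apply Lemma \ref{partition}, and then \eqref{gr} to each $\vphi\vphi_i$. It follows that $K*_t\nu=0$. Integrating in $x$, we get $\langle\nu,K(t-\cdot)\rangle=0$ for all large $t$. Multiplying by $t^{2-\frac1{2s}}$ and letting $t\to\infty$, we obtain $\langle\nu,1\rangle=0$.

For the example, take $E=F\times[0,1]$, where $F$ is a compact set of Hausdorff dimension $N-2s$ with $\HH^{N-2s}(F)=0$. Then $\HH_p^N(E)=0$, while products of Frostman measures on $F$ with Lebesgue measure show that $\dim_{H,p}E\ge N$.

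(b) By Frostman's lemma in the parabolic space, $E$ carries a measure $\mu\ne0$ with $\mu(B_p(\bx,r))\le r^\alpha$ for some $\alpha>N$. Then $0\le P_s*\mu\le C_\mu(1+|t|)^{-N/m}$ and $\int P_s*\mu(x,t)\,dx\le\|\mu\|$. So $P_s*\mu$ belongs to $L^1\cap L^\infty$ in each of the variables $x$ and $t$, uniformly in the other. The kernels $x_j/|x|^{N+2s}$ and $K$ belong to $L^1+L^\infty$ in their respective variables. Hence a positive multiple of $\mu$ satisfies \eqref{MPdef}.
\end{proof}

\end{document}
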